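\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Periods, automorphic induction and base change]{Periods and local-global principles for quadratic automorphic induction and base change}
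\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the image of quadratic automorphic induction is detected by a period, in every rank. A cuspidal representation of $\GL_{2n}$ over a number field is induced from a quadratic extension $E$ if and only if its integral over $\Sp_{2n}$ against the theta series of the norm form of $E$ is non-zero. This period satisfies a local-global principle with no further obstruction, and we classify the generic representations of $p$-adic $\GL_{2n}$ that support it.

The global result extends to quaternionic inner forms. The same argument extends Jacquet's characterization of quadratic base change by unitary periods to all central simple algebras with an involution of the second kind. No comparison of relative trace formulas is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A guiding idea of the relative Langlands program is that the image of a functorial transfer can be recognized by the non-vanishing of a period integral. For general linear groups, Shalika periods detect the transfer from odd orthogonal groups \cite{JS90}, and Galois periods detect the transfer from unitary groups \cite{Fli88}. Both facts rest on integral representations of $L$-functions. Unitary periods detect quadratic base change. This theorem of Jacquet \cite{Jac05}, which goes back to \cite{HLR86} for $\GL_2$, was proved by a comparison of relative trace formulas.

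A quadratic extension $E/F$ gives rise to a second transfer, automorphic induction from $\GL_n$ over $E$ to $\GL_{2n}$ over $F$. For $n=1$ its image is described by binary theta series \cite{ST69,LL79}. To our knowledge, no period was known to detect its image in general. Here we provide one. We also extend both characterizations to inner forms, where the Whittaker coefficients that enter Jacquet's trace formula are not available.

Throughout the introduction $F$ is a number field with ring of adeles $\A$, and $E/F$ is a quadratic extension with Galois involution $c$ and quadratic character $\eta$. For an $F$-group $H$ we write $[H]=H(F)\bs H(\A)$.

\subsection{The main result: automorphic induction}
Fix a non-trivial character $\psi$ of $\A/F$. The norm form of $E$ defines a Weil representation $\omega$ of $\Sp_{2n}(\A)$ on the Schwartz space of $\A_E^n$, and theta functions
\[
\theta(h,\Phi)=\sum_{x\in E^n}\omega(h)\Phi(x).
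\]
For a cusp form $\phi$ on $\GL_{2n}(\A)$ set
\[
\Per(\phi,\Phi)=\int_{[\Sp_{2n}]}\phi(h)\,\theta(h,\Phi)\,dh .
\]
Without the theta function this integral vanishes on all cusp forms \cite{JR92}.

\begin{theorem}\label{thm AI}
For an irreducible cuspidal automorphic representation $\pi$ of $\GL_{2n}(\A)$ the following are equivalent:
\begin{enumerate}
\item $\Per$ does not vanish identically on $\pi\otimes\omega$;
\item $\Hom_{\Sp_{2n}(F_v)}(\pi_v\otimes\omega_v,\C)\ne0$ for every place $v$ of $F$;
\item $L(s,\pi\times\pi^\vee\otimes\eta)$ has a pole at $s=1$;
\item $\pi$ is automorphically induced from a cuspidal representation of $\GL_n(\A_E)$.
\end{enumerate}
\end{theorem}

The choice of period is suggested by the duality of \cite{BZSV24}. When $E=F\times F$, the analogous period is dual to the linear period and is attached to the Levi subgroup $\GL_n\times\GL_n$ of the dual group. See \cite{LWX25} for the related space $\Sp_{2n}\bs\GL_{2n+1}$.

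Next we pass to inner forms. We write $\JL$ for the global Jacquet--Langlands transfer. Let $D$ be a quaternion division $F$-algebra that contains $E$. A Hermitian form on $W=D^n$ defines an inner form $\Un(W)\subset\GL_n(D)$ of $\Sp_{2n}$. It carries theta functions attached to $E$ (see Section \ref{ss theta}), and hence a period $\Per_W$.

\begin{theorem}\label{thm Qu}
Let $\pi$ be an irreducible cuspidal automorphic representation of $\GL_n(D_\A)$ with $\JL(\pi)$ cuspidal. Then $\Per_W$ is non-zero on $\pi$ for some Hermitian form on $W$ if and only if $\JL(\pi)$ is automorphically induced from $\GL_n(\A_E)$.
\end{theorem}

If $D$ splits at all real places, there is only one form up to isometry.

\subsection{The main result: base change}
Let $A$ be a central simple $E$-algebra of degree $N$ that admits an involution extending $c$. Each such involution $*$ defines a unitary group $\Un(A,*)=\{g: gg^*=1\}$ over $F$.

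\begin{theorem}\label{thm BC}
Let $\pi$ be an irreducible cuspidal automorphic representation of $A_\A^\times$ with $\JL(\pi)$ cuspidal. The following are equivalent:
\begin{enumerate}
\item the period over $[\Un(A,*)]$ is non-zero on $\pi$ for some involution $*$ extending $c$;
\item $\JL(\pi)$ is the base change of a cuspidal representation of $\GL_N(\A)$.
\end{enumerate}
\end{theorem}

For a matrix algebra this is Jacquet's theorem, which was refined in \cite{FLO12}. For $N=2$ it can be expressed in terms of Galois periods on quaternion algebras, for which see \cite{FH94,MOY25}. We believe that the remaining cases are new.

Our theorems are non-vanishing criteria. We do not prove an Euler factorization of the periods. When several forms are available in Theorems \ref{thm Qu} and \ref{thm BC}, we do not decide which of them carry a period.

\subsection{Our technique of proof and the main local result}
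We start from the doubling method of Matringe, Offen and Yang \cite{MOY25}, which builds on \cite{JR92,JLR99,LR03}. To study a period on $\pi$, they integrate an Eisenstein series induced from $\pi\otimes\pi$ over a period subgroup of twice the size. They then use that the intertwining operator $M(s)$ satisfies $M(0)=-1$. For their symmetric pairs the closed orbit carries the unknown period, and the open orbit carries a Petersson pairing. The main difficulty is to find the order of the pole of the open intertwining period.

For the periods above the two orbits exchange roles. The open orbits carry the unknown period. The closed orbit carries a twisted Petersson pairing, which is non-zero when $\JL(\pi)$ lies in the image of the transfer. Its contribution occurs exactly at $s=0$. In the symplectic case, the theta function moves it to this point and supplies the twist by $\eta$.

Suppose that the period of $\pi$ vanishes. The period of a pseudo Eisenstein series then sees only the value at $s=0$ of the inducing section. Since $M(0)=-1$, every such value is attained by a section whose pseudo Eisenstein series is zero. The twisted Petersson pairing must therefore vanish.

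The opposite implication is local. In the symplectic case we prove the following.

\begin{theorem}\label{thm local}
Let $E/F$ be a quadratic extension of $p$-adic fields and let $\pi$ be an irreducible representation of $\GL_{2n}(F)$. If $\Hom_{\Sp_{2n}(F)}(\pi\otimes\omega,\C)\neq0$ then $\pi\simeq\pi\otimes\eta$. The converse holds if $\pi$ is generic.
\end{theorem}

The first assertion is proved in Section \ref{s local}, and the global theorems in Sections \ref{s global} and \ref{s LG}. The second assertion is deduced from Theorem \ref{thm AI} in Section \ref{s generic}.

\section{Notation and preliminaries}

\subsection{Three families of isometry groups}
We fix a division algebra $\D$ with an involution $x\mapsto\bar x$, a sign $\varepsilon$ and an integer $m\ge1$, in one of the following ways.
\begin{description}
\item[(Sp)] $\D=F$, $\varepsilon=-1$, and $m$ is even.
\item[(Qu)] $\D$ is a quaternion division $F$-algebra containing $E$, with its canonical involution, and $\varepsilon=1$.
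\item[(U)] $\D$ is a central division $E$-algebra, the involution extends $c$, and $\varepsilon=1$.
\end{description}
A \emph{space} is a finite dimensional right $\D$-vector space $W$ with a non-degenerate $\varepsilon$-Hermitian form. Its isometry group, viewed over $F$, is $\Un(W)$.

Let $G=\GL_m(\D)$, also viewed over $F$, and let $N=m\deg\D$. Let $\nu=|\Nrd|$, where the absolute value is that of the center of $\D$. Write $G(\A)=A^+\times G(\A)^1$, where $G(\A)^1=\ker\nu$ and $A^+\simeq\R_{>0}$ is central, and put $[G]^1=G(F)\bs G(\A)^1$. Set $\iota(g)={}^t\bar g^{-1}$ and
\[
(\xi,e)=\begin{cases}(\eta\circ\Nrd,\ 1)&\text{in cases (Sp) and (Qu)},\\ (1,\ 0)&\text{in case (U)}.\end{cases}
\]

We now double these data. Let $W'=\D^{2m}$ with Gram matrix $\left(\begin{smallmatrix}0&I_m\\ \varepsilon I_m&0\end{smallmatrix}\right)$, and put $G'=\GL_{2m}(\D)$ and $H'=\Un(W')$. The span $Y_0$ of the first $m$ basis vectors is totally isotropic. Let $P=MU$ be its stabilizer in $G'$, with $M=G\times G$. The parabolic subgroup $Q=P\cap H'$ of $H'$ has a Levi factor consisting of the elements $j(g)=\diag(g,\iota(g))$. Its unipotent radical is $\{X\in M_m(\D):{}^t\bar X=-\varepsilon X\}$. This has dimension $N(N+1)/2$ over $F$ in the first two cases and $N^2$ in the third. The modulus characters are therefore
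\begin{equation}\label{eq modulus}
\delta_P^{1/2}(j(g))=\nu(g)^N,\qquad \delta_Q(j(g))=\nu(g)^{N+e}.
\end{equation}

\subsection{Theta functions and periods}\label{ss theta}
In case (Sp) let $V$ be $E$ with its norm form. In case (Qu) write $E=F(\delta)$ with $\bar\delta=-\delta$, and let $V$ be $\D$ with the skew-Hermitian form $x\delta\bar y$. In both cases $V$ is anisotropic.

For a space $W$, the metaplectic cover of $\Sp(W\otimes_\D V)(\A)$ splits over $\Un(W)(\A)$, compatibly with the splitting over rational points \cite{Kud94}. This splitting is unique, because $\Un(W)$ has no non-trivial automorphic characters, by strong approximation. We obtain a Weil representation $\omega_W$. Its smooth vectors give \emph{theta functions} on $[\Un(W)]$, which have moderate growth. At a place where $\D$ splits, Morita equivalence turns case (Qu) into case (Sp), with $\psi_v$ possibly rescaled. In case (U) we let $\omega_W$ be trivial, so that the theta functions are the constants.

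For a totally isotropic subspace $R\subset W'$, let $N_R$ be the unipotent radical of its stabilizer in $H'$. Let $Z_R\subset N_R$ be the subgroup that acts trivially on $R^\perp$, so that
\[
N_R/Z_R\simeq\Hom_\D(R^\perp/R,R).
\]
For a theta function $\theta$ on $[H']$ put $\theta^R(h)=\int_{[Z_R]}\theta(zh)\,dz$.

\begin{lemma}\label{lem theta}
Let $\theta$ be a theta function on $[H']$.
\begin{enumerate}
\item If $Y\subset W'$ is non-degenerate and $h\in H'(\A)$, then $u\mapsto\theta(uh)$ is a theta function on $[\Un(Y)]$.
\item The function $\theta^R$ is left invariant under $N_R(\A)$.
\item We have $\theta^{Y_0}(j(g)h)=\xi(g)\nu(g)^e\theta^{Y_0}(h)$. Moreover, $\theta^{Y_0}(1)\ne0$ for some $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (U) is trivial. In the other cases, the restriction of $\omega_{W'}$ to $\Un(Y)\times\Un(Y^\perp)$ is the completed tensor product of $\omega_Y$ and $\omega_{Y^\perp}$, compatibly with theta functions. This gives (1).

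For (2) and (3) we use the mixed model, as in \cite{Ral84}. Let $k=\dim R$. The model consists of Schwartz functions on $V^k(\A)$ with values in $\omega_{R^\perp/R}$, and $\theta$ is a sum over $x\in V^k(F)$. The group $Z_R$ acts on the value at $x$ by the character attached to the Gram matrix of $x$. Since $V$ is anisotropic, this character is trivial only for $x=0$. Thus $\theta^R$ is the term $x=0$. On the value at $0$, the group $N_R$ acts trivially and $\GL(R)$ acts by $\eta(\Nrd)|\Nrd|$. In particular, $\theta^{Y_0}(h)=\omega_{W'}(h)\Phi(0)$, where $\Phi$ is the Schwartz function that defines $\theta$.
\end{proof}

A rapidly decreasing function on $[G]^1$ restricts to a rapidly decreasing function on the automorphic quotient of an isometry group contained in $G$; see \cite[Proposition A.1.1]{BP21}. The same holds for $G'$. The following integrals therefore converge absolutely.

\begin{definition}
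A cuspidal automorphic representation $\pi$ of $G(\A)$ is \emph{distinguished} if
\[
\Per_W(\phi,\theta)=\int_{[\Un(W)]}\phi(h)\theta(h)\,dh\ne0
\]
for some structure of a space on $W=\D^m$, some smooth vector $\phi$ of $\pi$ and some theta function $\theta$. Given $W$, we call $\pi_v$ \emph{distinguished} if $\pi_v\otimes\omega_{W,v}$ has a non-zero $\Un(W)(F_v)$-invariant linear form, continuous if $v$ is archimedean.
\end{definition}

\subsection{The Jacquet--Langlands correspondence and the quadratic transfers}\label{ss JL}
We use the transfer $\JL$ of \cite{Bad08,BR10}. We also use multiplicity one and strong multiplicity one: two irreducible spaces of cusp forms on $G(\A)$ with isomorphic components at almost all places are equal \cite[Theorem 18.1]{BR10}.

In all global statements $\pi$ is an irreducible cuspidal automorphic representation of $G(\A)$ such that $\Pi=\JL(\pi)$ is cuspidal. Twisting by $\nu^s$ affects none of our assertions. We therefore assume that $\pi$ is trivial on $A^+$, so that it is unitary. Consider the condition
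\begin{equation}\label{eq star}
\Pi\simeq\Pi\otimes\eta\ \text{ in cases (Sp) and (Qu)},\qquad \Pi\simeq\Pi^c\ \text{ in case (U)}.
\end{equation}
By \cite[Chapter 3, Theorems 4.2 and 6.2]{AC89}, it holds if and only if $\Pi$ is the automorphic induction, respectively the base change, of a cuspidal representation. By \cite{JS81}, $\Pi\simeq\Pi\otimes\eta$ if and only if $L(s,\Pi\times\Pi^\vee\otimes\eta)$ has a pole at $s=1$.

\begin{lemma}\label{lem pairing}
If \eqref{eq star} holds, there are $\phi_1,\phi_2\in\pi$ such that
\[
\int_{[G]^1}\phi_1(g)\,\phi_2(\iota(g))\,\xi(g)\,dg\ne0 .
\]
\end{lemma}

\begin{proof}
The functions $\xi\cdot(\phi\circ\iota)$, for $\phi\in\pi$, form an irreducible cuspidal representation. At almost all places it agrees with $\Pi^\vee\otimes\eta$ in cases (Sp) and (Qu), and with $(\Pi^c)^\vee$ in case (U). By \eqref{eq star} it agrees with $\pi^\vee$ at almost all places. It is therefore the space of complex conjugates of the functions in $\pi$.
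\end{proof}

\subsection{Eisenstein series and intertwining operators}\label{ss Eis}
Fix a standard maximal compact subgroup $K$ of $G'(\A)$. Let $I$ be the space of $K$-finite functions $\varphi$ on $U(\A)M(F)\bs G'(\A)$ such that, for every $k\in K$, the function $x\mapsto\delta_P^{-1/2}(x)\varphi(xk)$ on $M(\A)$ lies in $\pi\otimes\pi$. Define
\[
t(u\diag(g_1,g_2)k)=\nu(g_1g_2^{-1}),\qquad u\in U(\A),\ k\in K .
\]
For $\operatorname{Re}s\gg0$ the Eisenstein series $\sum_{\gamma\in P(F)\bs G'(F)}(t^s\varphi)(\gamma g)$ converges absolutely. Its constant term along $P$ is
\begin{equation}\label{eq constant}
t^s\varphi+t^{-s}M(s)\varphi,
\end{equation}
where $M(s)$ is the standard intertwining operator attached to $\left(\begin{smallmatrix}0&I_m\\ I_m&0\end{smallmatrix}\right)$ \cite[II.1.7]{MW95}. The vectors of $I$ with $K$-types in a given finite set form a finite dimensional space, which is stable under $M(s)$. On such a space the following facts hold.
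\begin{enumerate}
\item[(M1)] $M(s)$ is meromorphic on $\C$ and $M(s)M(-s)=1$ \cite[IV.1.10]{MW95}.
\item[(M2)] The matrix entries of $M(s)$ are quotients of entire functions of finite order \cite{Mul89}.
\item[(M3)] $M(s)$ is holomorphic at $s=0$ and $M(0)=-1$.
\end{enumerate}
When $\D$ is a field, (M3) follows from \cite[Proposition 6.3]{KS88} and the simplicity of the pole of $L(s,\pi\times\pi^\vee)$ at $s=1$. For inner forms it is \cite[Lemma 8.3]{MOY25}, whose proof involves only the group $\GL_m(\D)$ and the cuspidality of $\JL(\pi)$.

\section{Local distinction: a necessary condition}\label{s local}

In this section $E/F$ is a quadratic extension of $p$-adic fields. For a symplectic form $x$ on $W=F^{2n}$, let $\omega_x$ be the Weil representation of $\Sp(x)$ attached to the norm form of $E$. Its contragredient is $\omega_{-x}$.

\begin{lemma}\label{lem orbit}
Let $x$ and $x'$ be symplectic forms on $W$ with $\eta(\Pf x'/\Pf x)=-1$. A linear form on $\omega_x\otimes\omega_{-x'}$ that is invariant under all unipotent elements of $\Sp(x)\cap\Sp(x')$ is zero.
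\end{lemma}

\begin{proof}
Write $x'=x(T\,\cdot,\cdot)$. By the classification of pairs of alternating forms \cite{Sch76}, $W$ is a direct sum of $T$-stable blocks that are orthogonal for both forms. Each block is $B^2$, where $B=F[T]/(f^r)$ for an irreducible polynomial $f$. On this block
\[
x=\lambda\circ{\det}_B,\qquad x'=\lambda\circ(T\,{\det}_B),
\]
where $\lambda:B\to F$ is a linear form such that the pairing $\lambda(ab)$ is non-degenerate.

Let $L=B/fB$ and let $t_0$ be the image of $T$ in $L$. The block contributes the factor $\Nm_{L/F}(t_0)^r$ to $\Pf x'/\Pf x$. We may therefore choose a block with $r$ odd and $\eta(\Nm_{L/F}t_0)=-1$. Then $L\otimes_FE$ is a field, and $t_0$ is not a norm from it.

The group $\SL_2(B)$ lies in $\Sp(x)\cap\Sp(x')$ and is generated by unipotent elements. Give $X=(B\otimes_FE)^2$ the $B$-valued quadratic form
\[
q(y,y')=\Nm(y)-T\Nm(y').
\]
The restriction of $\omega_x\otimes\omega_{-x'}$ to $\SL_2(B)$ is a direct sum of copies of its Weil representation on $C_c^\infty(X)$. There the upper unipotent element with entry $b\in B$ acts by multiplication by $\psi(\lambda(bq))$. The Weyl element acts by a multiple of the Fourier transform attached to $\lambda\circ q$. It suffices to show that an invariant distribution $\mu$ on $X$ is zero.

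The reduction of $q$ modulo $f$ is anisotropic over $L$. Hence $q(f^iy)$ is $f^{2i}$ times a unit whenever $y\notin fX$. The zero set of $q$ is thus the subspace $X_0=f^{(r+1)/2}X$. Both $\mu$ and its Fourier transform are supported on $X_0$. By the second property, $\mu$ is invariant under translation by $X_0^\perp=f^{(r-1)/2}X$. This subspace is strictly larger than $X_0$, so $\mu=0$.
\end{proof}

\begin{proposition}\label{prop necessary}
An irreducible distinguished representation $\pi$ of $\GL_{2n}(F)$ satisfies $\pi\simeq\pi\otimes\eta$.
\end{proposition}

\begin{proof}
Write $G=\GL_{2n}(F)$ and $H=\Sp(x)$. Let $\ell$ be a non-zero $H$-invariant form on $\pi\otimes\omega_x$. The involution of $G$ with fixed group $H$ takes $\pi$ to $\pi^\vee$ \cite{GK75}. Conjugation by a similitude of multiplier $-1$ takes $\omega_x$ to $\omega_{-x}$. Hence there is also a non-zero $H$-invariant form $\ell'$ on $\pi^\vee\otimes\omega_{-x}$.

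For $\Phi'\in\omega_{-x}$ let $\ell'_{\Phi'}=\ell'(\,\cdot\otimes\Phi')$. For $f\in C_c^\infty(G)$, the vector $\pi(f)\ell'_{\Phi'}$ lies in $\pi$. Set
\[
J(f,\Phi,\Phi')=\ell\big(\pi(f)\ell'_{\Phi'}\otimes\Phi\big).
\]
This is a non-zero $H\times H$-invariant form on $C_c^\infty(G)\otimes\omega_x\otimes\omega_{-x}$. It depends on $f$ only through $\pi(f)$.

Consider the open and closed set $G^-=\{g:\eta(\det g)=-1\}$. The stabilizer of $g\in G^-$ in $H\times H$ is $\Sp(x)\cap\Sp(x')$, where $x'=x(g^{-1}\cdot,g^{-1}\cdot)$. It acts on the fiber at $g$ by $\omega_x\otimes\omega_{-x'}$, and $\Pf x'/\Pf x=\det g^{-1}$. Modulus characters are trivial on unipotent elements. By Lemma \ref{lem orbit} and Frobenius reciprocity, no orbit in $G^-$ carries a non-zero invariant distribution with these coefficients. The action is algebraic, so neither does $G^-$ \cite[Theorems 6.9 and 6.15]{BZ76}. Consequently
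\[
J(f,\Phi,\Phi')=J(f\cdot\eta\circ\det,\Phi,\Phi').
\]
Suppose that $\pi\not\simeq\pi\otimes\eta$. For every $f$ there is then an $f'$ with $\pi(f')=\pi(f)$ and $\pi(f'\cdot\eta\circ\det)=0$. This gives $J=0$, a contradiction.
\end{proof}

\section{Global theory: periods of pseudo Eisenstein series}\label{s global}

We return to number fields and to the notation of Section \ref{ss Eis}.

\subsection{Pseudo Eisenstein series}
A \emph{section} is a finite sum $\Xi(s)=\sum_ic_i(s)\varphi_i$, where $\varphi_i\in I$ and each $c_i$ is entire and rapidly decreasing on vertical strips. Put
\[
f_i(r)=\frac1{2\pi}\int_\R c_i(\sigma+iy)r^{\sigma+iy}\,dy,\qquad r>0.
\]
This is independent of $\sigma\in\R$. Hence $f_i(r)=O(r^\sigma)$ for every $\sigma$, and Mellin inversion gives
\begin{equation}\label{eq mellin}
\int_0^\infty f_i(r)\,\frac{dr}r=c_i(0).
\end{equation}
Define
\[
\varphi_\Xi(g)=\sum_if_i(t(g))\varphi_i(g),\qquad
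\mathcal E_\Xi(g)=\sum_{\gamma\in P(F)\bs G'(F)}\varphi_\Xi(\gamma g).
\]
The $f_i$ need not have compact support, so we record the convergence.

\begin{lemma}\label{lem decay}
The sum $\sum_\gamma|\varphi_\Xi(\gamma g)|$ is rapidly decreasing on $[G']^1$.
\end{lemma}

\begin{proof}
Fix a height $\|\cdot\|$ on $G'(\A)^1$. Let $\|g\|_P$ and $\|g\|_{G'}$ be its infima over $U(\A)M(F)g$ and $G'(F)g$. Fix a large $\sigma$. Cusp forms and the $f_i$ decrease rapidly, so for every $b>0$
\[
|\varphi_\Xi(g)|\ll_b\|g\|_P^{-b}\,t(g)^\sigma .
\]
Since $[U]$ is compact, $\|g\|_{G'}\ll\|\gamma g\|_P$ uniformly in $\gamma\in G'(F)$. Our sum is therefore $\ll_b\|g\|_{G'}^{-b}\sum_\gamma t(\gamma g)^\sigma$. The last sum is a convergent Eisenstein series. It has moderate growth and does not depend on $b$.
\end{proof}

\begin{proposition}\label{prop null}
For every $\varphi\in I$ there is a section $\Xi$ with $\Xi(0)=\varphi$ and $\mathcal E_\Xi=0$.
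\end{proposition}

\begin{proof}
By (M2) there is a non-zero entire function $d$ of finite order such that $d(s)M(s)\varphi$ is entire of finite order. As $M(s)$ is holomorphic at $0$, we may divide $d$ by a power of $s$ and assume that $d(0)=1$. Put $a(s)=d(s)\exp(s^{4l+2})$ for a large integer $l$. Both $a(s)$ and $a(s)M(s)\varphi$ then decrease rapidly on vertical strips. Thus
\[
\Xi(s)=\tfrac12\big(a(s)\varphi-a(-s)M(-s)\varphi\big)
\]
is a section. By (M3) we have $\Xi(0)=\varphi$, and by (M1)
\[
M(s)\Xi(s)=-\Xi(-s).
\]
Take $s=\sigma+iy$ with $\sigma$ large. By \eqref{eq constant}, the constant term of $\mathcal E_\Xi$ along $P$ is
\[
\frac1{2\pi}\int_\R t^{s}\,\Xi(s)\,dy-\frac1{2\pi}\int_\R t^{-s}\,\Xi(-s)\,dy=\varphi_\Xi-\varphi_\Xi=0 .
\]
By Lemma \ref{lem decay}, the integral of $|\mathcal E_\Xi|^2$ over $[G']^1$ unfolds to the integral of $\overline{\varphi_\Xi}$ against this constant term. Hence $\mathcal E_\Xi=0$.
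\end{proof}

\subsection{The closed intertwining period}
Fix a maximal compact subgroup $K_H$ of $H'(\A)$ with $H'(\A)=Q(\A)K_H$. For $\varphi\in I$ and a theta function $\theta$ on $[H']$ set
\[
Z(\varphi,\theta)=\int_{K_H}\theta^{Y_0}(k)\int_{[G]^1}\varphi(j(g)k)\,\xi(g)\,dg\,dk .
\]

\begin{lemma}\label{lem closed}
If \eqref{eq star} holds then $Z$ is not identically zero.
\end{lemma}

\begin{proof}
Let $z(k)$ be the integrand of the outer integral. It is a continuous function on the compact space $(Q(\A)\cap K_H)\bs K_H$, which embeds in $P(\A)\bs G'(\A)$. By Lemmas \ref{lem theta}(3) and \ref{lem pairing}, we can choose $\varphi$ and $\theta$ so that $z(1)\ne0$.

If $\beta$ is a $K$-finite function on $P(\A)\bs G'(\A)$, then $\beta\varphi\in I$ and $Z(\beta\varphi,\theta)=\int_{K_H}\beta z$. Such functions are dense among continuous functions. The integral is non-zero when $\beta$ is close enough to $\bar z$ on $K_H$.
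\end{proof}

\subsection{Unfolding}

\begin{proposition}\label{prop unfold}
Assume that $\pi$ is not distinguished. There is a constant $\kappa>0$ such that, for every section $\Xi$ and every theta function $\theta$ on $[H']$,
\[
\int_{[H']}\mathcal E_\Xi(h)\theta(h)\,dh=\kappa\,Z(\Xi(0),\theta).
\]
\end{proposition}

\begin{proof}
The map $\gamma\mapsto Y=\gamma^{-1}Y_0$ identifies $P(F)\bs G'(F)$ with the set of $m$-dimensional subspaces of $W'$. Let $H'_Y$ be the stabilizer of $Y$. By Lemma \ref{lem decay}, the integral is the absolutely convergent sum, over the $H'(F)$-orbits, of
\[
\int_{H'_Y(F)\bs H'(\A)}\varphi_\Xi(\gamma h)\theta(h)\,dh .
\]
Conjugation by $\gamma$ identifies $\GL(Y)\times\GL(W'/Y)$ with $M=P/U$. Let $R=Y\cap Y^\perp$ be the radical of $Y$. There are three cases.

\emph{Case 1: $R=0$.} Here $H'_Y=\Un(Y)\times\Un(Y^\perp)$, and we integrate first over $[\Un(Y)]$. This group acts trivially on $W'/Y$, and $\nu$ is trivial on it. For fixed $h$, the function $u\mapsto\varphi_\Xi(\gamma uh)$ is therefore the restriction to $\Un(Y)(\A)$ of a smooth vector of $\pi$. By Lemma \ref{lem theta}(1), the inner integral is a value of $\Per_Y$ on $\pi$. It vanishes by assumption.

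\emph{Case 2: $0\ne R\ne Y$.} Since $R\subset Y\subset R^\perp$, the group $N_R$ is a normal subgroup of $H'_Y$. We integrate first over $[N_R]$. Its subgroup $Z_R$ acts trivially on $Y$ and on $W'/Y$, so $\gamma Z_R\gamma^{-1}\subset U$. By Lemma \ref{lem theta}(2),
\[
\int_{[N_R]}\varphi_\Xi(\gamma nh)\theta(nh)\,dn=\theta^R(h)\int_{[N_R/Z_R]}\varphi_\Xi(\gamma nh)\,dn .
\]
From $R^\perp=Y+Y^\perp$ we get
\[
N_R/Z_R=\Hom_\D(Y/R,R)\oplus\Hom_\D(Y^\perp/R,R).
\]
The first summand acts trivially on $Y^\perp$, hence on its dual $W'/Y$. It maps isomorphically onto the unipotent radical of the stabilizer of $R$ in $\GL(Y)$, which is a proper parabolic subgroup. The integral over this summand vanishes because $\pi$ is cuspidal.

\emph{Case 3: $R=Y$.} By Witt's theorem there is one such orbit. We take $\gamma=1$, so that $H'_Y=Q$. Integration over the unipotent radical of $Q$ replaces $\theta$ by $\theta^{Y_0}$. By the Iwasawa decomposition the contribution is, for suitable measures,
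\[
\int_{K_H}\int_{[G]^1}\int_{A^+}\varphi_\Xi(j(ag)k)\,\theta^{Y_0}(j(ag)k)\,\delta_Q(j(a))^{-1}\,da\,dg\,dk .
\]
Since $\pi$ is trivial on $A^+$, \eqref{eq modulus} and Lemma \ref{lem theta}(3) give
\begin{align*}
\varphi_\Xi(j(ag)k)&=\nu(a)^N\sum_if_i\big(\nu(a)^2t(k)\big)\,\varphi_i(j(g)k),\\
\theta^{Y_0}(j(ag)k)&=\nu(a)^e\,\xi(g)\,\theta^{Y_0}(k).
\end{align*}
The factor $\nu(a)^{N+e}$ cancels against $\delta_Q(j(a))^{-1}$. By \eqref{eq mellin}, the integral of $f_i(\nu(a)^2t(k))$ over $A^+$ is $\kappa c_i(0)$, where $\kappa$ depends only on the measure. The contribution is therefore $\kappa Z(\Xi(0),\theta)$.
\end{proof}

\section{The local-global principle and its consequences}\label{s LG}

\begin{theorem}\label{thm main}
In each of the cases {\rm(Sp)}, {\rm(Qu)} and {\rm(U)}, let $\pi$ be an irreducible cuspidal automorphic representation of $G(\A)$ with $\Pi=\JL(\pi)$ cuspidal. The following are equivalent:
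\begin{enumerate}
\item $\pi$ is distinguished;
\item for some $W$, the component $\pi_v$ is distinguished for every place $v$;
\item for some $W$, the component $\pi_v$ is distinguished for almost every place $v$;
\item condition \eqref{eq star} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
A non-zero period is non-zero on a pure tensor. Fixing the components of this tensor away from $v$ gives an invariant form at $v$. Thus (1) implies (2), and (2) clearly implies (3).

Assume (3), and discard the finitely many places where the data are ramified or archimedean, or where $\pi_v$ is not distinguished. In cases (Sp) and (Qu), Proposition \ref{prop necessary} gives $\Pi_v\simeq\Pi_v\otimes\eta_v$ if $v$ is inert, while $\eta_v=1$ if $v$ is split.

In case (U) the argument is the classical one. At an inert place, an unramified representation is Galois invariant. At a place that splits into $w$ and $w'$, the unitary group is conjugate to $\{(g,{}^tg^{-1})\}$ in $\GL_N(F_v)\times\GL_N(F_v)$, so distinction gives $\Pi_w\simeq\Pi_{w'}$. In all cases (4) follows by strong multiplicity one.

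Finally, assume (4) and suppose that $\pi$ is not distinguished. By Lemma \ref{lem closed} there are $\varphi$ and $\theta$ with $Z(\varphi,\theta)\ne0$. By Proposition \ref{prop null} there is a section $\Xi$ with $\Xi(0)=\varphi$ and $\mathcal E_\Xi=0$. Proposition \ref{prop unfold} now gives
\[
0=\int_{[H']}\mathcal E_\Xi(h)\theta(h)\,dh=\kappa\,Z(\varphi,\theta)\neq0 .
\]
This contradiction proves (1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm AI}, \ref{thm Qu} and \ref{thm BC}]
By the results recalled after \eqref{eq star}, these are the cases (Sp), (Qu) and (U) of Theorem \ref{thm main}. For the last one, write $A=M_m(\D)$. The division algebra $\D$ has an involution extending $c$, and the involutions of $A$ extending $c$ are the adjoint involutions of the Hermitian forms on $\D^m$ \cite[Theorems 3.1 and 4.2]{KMRT98}.
\end{proof}

\section{Distinguished generic representations}\label{s generic}

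Let $E/F$ again be a quadratic extension of $p$-adic fields. We write $\times$ for normalized parabolic induction. We use the notation $N_R$ and $Z_R$ of Section \ref{ss theta} for any symplectic space. Since $E$ is a field, the proof of Lemma \ref{lem theta} applies locally. It shows that the coinvariants of $\omega$ under $Z_R$ and under $N_R$ coincide, and that $\GL(R)$ acts on them by $\eta(\det)|\det|$.

The proof of the second part of the next lemma adapts the homological argument of Blanc and Delorme \cite{BD08}.

\begin{lemma}\label{lem heredity}
\begin{enumerate}
\item If $\rho$ is an irreducible representation of $\GL_k(F)$, then $\rho\times(\rho\otimes\eta)$ is distinguished.
\item If $\pi_i$ is a distinguished representation of $\GL_{2n_i}(F)$ of finite length for $i=1,2$, then $\pi_1\times\pi_2$ is distinguished.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q$ be the Siegel parabolic subgroup of $H=\Sp_{2k}(F)$. By \cite{GK75} there is a non-zero linear form $b$ on $\rho\otimes(\rho\otimes\eta)$ that transforms under $\diag(g,{}^tg^{-1})$ by $\eta(\det g)$. For $\varphi$ in the induced representation and $\Phi\in\omega$, the function
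\[
h\mapsto b(\varphi(h))\,\omega(h)\Phi(0)
\]
transforms under $Q$ by $|\det|^{k+1}=\delta_Q$. Its integral over $Q\bs H$ is an invariant form. This form is non-zero, because $\varphi$ can have arbitrarily small support around the base point and any value there.

(2) Let $H=\Sp_{2n_1+2n_2}(F)$ and $\Lambda=\C[z,z^{-1}]$. Twist $\pi_1\otimes\pi_2$ by the $\Lambda^\times$-valued character $z^{\operatorname{val}\det g_1}$, induce, and tensor with $\omega$. We obtain a smooth representation $\V$ of $H$ over $\Lambda$, with
\[
\V/(z-1)\V=(\pi_1\times\pi_2)\otimes\omega .
\]
The $H$-orbits of $2n_1$-dimensional subspaces $Y$ are indexed by the dimension $k$ of the radical $R$ of $Y$. They give a finite filtration of $\V$. The piece $\V_k$ is compactly induced from the stabilizer
\[
S_k=\big(\GL(R)\times\Sp(Y/R)\times\Sp(Y^\perp/R)\big)\ltimes N_R .
\]
The piece $\V_0$ is a subrepresentation. By Frobenius reciprocity, the invariant forms on $\pi_1$ and $\pi_2$ give a non-zero $\Lambda$-linear map $\lambda:H_0(H,\V_0)\to\Lambda$.

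Let $k>0$. By Shapiro's lemma and the exactness of $N_R$-coinvariants, $H_*(H,\V_k)$ is the homology of $S_k/N_R$ with coefficients in a twist of
\[
r(\pi_1)\otimes r(\pi_2)\otimes\omega_{N_R}\otimes\Lambda,
\]
where the $r(\pi_i)$ are Jacquet modules. They have finite length. Hence a uniformizer in the center of $\GL(R)$ acts on the coefficients by $z^kT$, where $p(T)=0$ for some non-zero complex polynomial $p$. A central element acts trivially on homology. The non-zero element $p(z^{-k})$ of $\Lambda$ therefore annihilates $H_*(H,\V_k)$.

It follows that the kernel and the cokernel of $H_0(H,\V_0)\to H_0(H,\V)$ are annihilated by a non-zero element $a\in\Lambda$. The map $\lambda$ vanishes on the kernel, since $\Lambda$ is a domain. Thus $v\mapsto\lambda(av)$ is a well-defined non-zero $\Lambda$-linear map $H_0(H,\V)\to\Lambda$. After dividing by a generator of its image we may assume that it is surjective. Its reduction modulo $z-1$ is the required form.
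\end{proof}

\begin{lemma}\label{lem discrete}
An irreducible essentially square-integrable representation $\delta$ of $\GL_k(F)$ with $\delta\simeq\delta\otimes\eta$ is distinguished.
\end{lemma}

\begin{proof}
By \cite{HH95}, $k$ is even and $\delta$ is the automorphic induction of an essentially square-integrable representation $\tau$ of $\GL_{k/2}(E)$ with $\tau^c\not\simeq\tau$. Choose a quadratic extension of number fields whose completion at some place $v$ is $E/F$. Unramified twists do not affect distinction. We may therefore assume that $\tau$ is the component at $v$ of a cuspidal representation \cite[Chapter 1, Lemma 6.5]{AC89}.

This cuspidal representation is not Galois invariant, so its automorphic induction is cuspidal. The component of the latter at $v$ is $\delta$ \cite{Hen12}. By Theorem \ref{thm AI}, $\delta$ is distinguished.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm local}]
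The first assertion is Proposition \ref{prop necessary}. Let $\pi$ be generic with $\pi\simeq\pi\otimes\eta$. Write $\pi=\delta_1\times\cdots\times\delta_r$ with each $\delta_i$ essentially square-integrable. The factors may be permuted freely, and their multiset is determined by $\pi$. It is therefore stable under twisting by $\eta$. So $\pi$ is a product of factors $\delta$ with $\delta\simeq\delta\otimes\eta$ and of factors $\delta\times(\delta\otimes\eta)$. These are distinguished by Lemmas \ref{lem discrete} and \ref{lem heredity}(1). By Lemma \ref{lem heredity}(2), so is $\pi$.
\end{proof}

\end{document}
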